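# Cohomological and numerical dynamical degrees of rational maps and correspondences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hu proved that the second ℓ-adic dynamical degree of a surjective self-morphism of an abelian variety equals its first numerical dynamical degree. Xie extended this to all degrees and to self-morphisms of all smooth projective varieties. We prove Hu's equality for every dominant rational map, and every dynamical correspondence, of every smooth projective variety in any characteristic. We also prove Truong's dynamical degree comparison conjecture in all degrees for dynamical correspondences in dimension at most three, for birational maps of fourfolds, and for pseudo-automorphisms of fivefolds. No standard conjecture is assumed.

## 1. Introduction

Let $X$ be a smooth projective variety of dimension $d\ge1$ over an algebraically closed field $\mathbf k$, and let $h$ be an ample divisor. Fix a prime $\ell\ne\operatorname{char}\mathbf k$ and an embedding $\iota:\mathbb Q_\ell\to\mathbb C$. Put $H^i(X)=H^i_{\text{ét}}(X,\mathbb Q_\ell)\otimes_\iota\mathbb C$.

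A *dynamical correspondence* $f$ of $X$ is a nonzero effective $d$-cycle on $X\times X$ all of whose components dominate both factors. The basic example is the graph of a dominant rational map. The iterates $f^n$ are formed at generic points, as for rational maps. In general $(f^n)^*\neq(f^*)^n$. Put $\deg_k(f)=f^*h^k\cdot h^{d-k}$ and
$$\lambda_k(f)=\lim_{n\to\infty}\deg_k(f^n)^{1/n},\qquad \chi_i(f)=\limsup_{n\to\infty}\big\|(f^n)^*|_{H^i(X)}\big\|^{1/n}.$$
The limit $\lambda_k(f)$ exists, is a birational invariant, and is the growth rate of $(f^n)^*$ on codimension $k$ cycles modulo numerical equivalence [T2].

Set $\Lambda_{2k}=\lambda_k$ and $\Lambda_{2k+1}=\sqrt{\lambda_k\lambda_{k+1}}$. For $0\le i\le 2d$, consider the inequality
$$\chi_i(f)\le\Lambda_i(f).\tag{$C_i$}$$
The number $\deg_k(f^n)$ is a matrix coefficient of $(f^n)^*|_{H^{2k}}$. Hence $(C_{2k})$ is equivalent to $\chi_{2k}(f)=\lambda_k(f)$, and it implies that the limsup is a limit. Truong asked whether this equality always holds [T1, Question 2]. It is the *dynamical degree comparison conjecture* [HT, Conjecture 1.3].

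### Known results

In characteristic zero, all $(C_i)$ follow from Hodge theory and an estimate of Dinh [Di]. In positive characteristic the following was known.

* Esnault and Srinivas [ES] treated automorphisms of surfaces.
* Truong [T1] proved $\max_i\chi_i=\max_k\lambda_k$ for morphisms. He has further results on correspondences over $\overline{\mathbb F}_p$ or under the standard conjecture $D$.
* Hu proved $\chi_2=\lambda_1$ for self-morphisms of abelian varieties [H1], and later treated all degrees [H2].
* Hu and Truong [HT] proved the conjecture for algebraically stable correspondences of abelian varieties and Kummer surfaces. Over $\overline{\mathbb F}_p$ they treated all dynamical correspondences of Kummer surfaces and, for infinitely many $\ell$, of abelian varieties. For general $X$ they deduced it from conjecture $D$ together with their Conjecture $G_r$.
* The strongest general result is due to Xie [X]: all $(C_i)$ hold for surjective **morphisms** of arbitrary $X$. He also compared the concave envelopes of the two sequences of logarithmic spectral radii for finite correspondences.

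Xie's theorems concern the powers of a single linear operator. For rational maps there is no such operator, and even the finiteness of $\chi_i(f)$ is listed as open in [HT, Remark 1.2].

### New results

**Theorem 1.** *Let $f$ be any dynamical correspondence of a smooth projective variety of any dimension $d$. Then $(C_i)$ holds for $i\le3$ and for $i\ge 2d-3$. In particular, for all $\ell$ and $\iota$,*
$$\chi_2(f)=\lambda_1(f)\qquad\text{and}\qquad\chi_{2d-2}(f)=\lambda_{d-1}(f).$$

**Theorem 2.** *We have $\chi_{2k}(f)=\lambda_k(f)$ and $\chi_{2k+1}(f)\le\sqrt{\lambda_k(f)\lambda_{k+1}(f)}$ in all degrees in each of the following cases:*

* *(a) $d\le3$ and $f$ is any dynamical correspondence;*
* *(b) $d=4$ and $f$ is any birational map;*
* *(c) $d=5$ and $f$ is a pseudo-automorphism, that is, a birational map such that neither $f$ nor $f^{-1}$ contracts a divisor.*

In cases (a) and (b) it follows that all $\chi_i(f)$ are finite, that $\max\chi_i=\max\lambda_k$, and that the $\chi_{2k}(f)$ are birational invariants independent of $\ell$ and $\iota$. This answers Questions 1, 2, 4 and 5 of [T1] in these cases. We do not prove the conjecture in the degrees $4\le i\le 2d-4$ for arbitrary $f$.

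### Method

Section 3 bounds the eigenvalues of a correspondence uniformly in terms of its degrees. It combines Xie's twisting by positive and negative powers of Frobenius [X] with the rescaling idea behind Conjecture $G_r$ of [HT].

Eigenvalue bounds do not control norms, because they cannot see numerically trivial correspondences. The main new step, in Section 4, is a two-sided recurrence for the operators $(f^n)^*$. Its error term factors through cohomology groups that are controlled by divisors, for which homological and numerical equivalence agree.

For $H^4$ of a fourfold, the error term also involves the transcendental cohomology of surfaces. Section 5 removes that part. The argument is modelled on the Picard–Manin space of a surface (see [BBS] for versions on fourfolds) and on the stabilization theorem of Diller and Favre [DF].

## 2. Conventions

Cycles have rational coefficients, Tate twists are trivialized, and $\rho$ denotes the spectral radius. Varieties are irreducible. Auxiliary smooth projective *schemes* are equidimensional but may be disconnected.

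A cycle $\gamma$ on $Y\times X$ induces $\gamma^*:H^*(X)\to H^*(Y)$ by $x\mapsto p_{1*}(\gamma\cdot p_2^*x)$. A linear map $H^a(X)\to H^b(Y)$ is *algebraic* if it is the restriction of some $\gamma^*$. Composites and Poincaré adjoints of algebraic maps are algebraic.

Dynamical correspondences between different $d$-dimensional varieties are defined as above. For prime $\Gamma\subset X\times Y$ and $\Gamma'\subset Y\times Z$, take the fibre of $\Gamma\times_Y\Gamma'$ over the generic point of $Y$, with its multiplicities. The push-forward of its closure to $X\times Z$ is the composite $\Gamma'\diamond\Gamma$. This operation extends bilinearly, is associative, and is reversed by the transposition $\Gamma\mapsto{}^t\Gamma$ (see [T2, HT]).

An *alteration* is a generically finite surjective morphism of projective varieties. For alterations $a,b:Y\to X$ of smooth varieties and a dynamical correspondence $\Gamma$ of $Y$, the definition gives
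$$b\diamond\Gamma\diamond{}^ta=(a\times b)_*\Gamma,\qquad (b\diamond\Gamma\diamond{}^ta)^*=a_*\Gamma^*b^*.\tag{2.1}$$
In particular $a\diamond{}^ta=(\deg a)\Delta_X$.

Put $\delta_{2k}(\Gamma)=\deg_k\Gamma$ and $\delta_{2k+1}(\Gamma)=\sqrt{\deg_k\Gamma\,\deg_{k+1}\Gamma}$. Then $\delta_i(f^n)^{1/n}\to\Lambda_i(f)$.

For a fixed alteration $\pi:Y\to X$ and an ample divisor $h_Y$, there is a constant $C$ such that
$$\deg_k\Gamma\le C\deg_k\big((\pi\times\pi)_*\Gamma\big)\tag{2.2}$$
for all dynamical correspondences $\Gamma$ of $Y$. Indeed, $\pi^*h$ is nef and big, so $c\,\pi^*h-h_Y$ is linearly equivalent to an effective divisor for some $c>0$. Both pullbacks of this divisor to a component of $\Gamma$ are effective. We may therefore replace the factors $h_Y$ by $c\,\pi^*h$ one at a time without decreasing the intersection number.

## 3. A uniform bound for eigenvalues

**Proposition 3.1.** *Let $c$ be an algebraic endomorphism of $H^i(X)$. There is a constant $C$ such that every dynamical correspondence $\Gamma$ of $X$ satisfies*
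$$\rho\big(c\,\Gamma^*|_{H^i(X)}\big)\le C\,\delta_i(\Gamma).$$

*Proof.* We first construct a number $q>1$ and a seminorm $|\cdot|$ on the $d$-cycles of $X\times X$ such that
$$\rho(c\,\gamma^*|_{H^i})\le C|\gamma|\quad\text{for all }\gamma,\tag{3.1}$$
$$|\gamma|\le C\sum_{j=0}^d q^{m(j-i/2)}\deg_j\gamma\quad\text{for all effective }\gamma\text{ and all }m\in\mathbb Z.\tag{3.2}$$

*Step 1: $\mathbf k=\overline{\mathbb F}_p$.* Let $\mathcal N$ be the complexified algebra of $d$-cycles on $X\times X$ modulo numerical equivalence. We use the usual intersection-theoretic composition, ordered so that $(\gamma\gamma')^*=\gamma^*\gamma'^*$. By Jannsen's theorem [J], $\mathcal N$ is a finite product of matrix algebras.

Choose $q$ so that $X$, $h$ and a set of cycles spanning $\mathcal N$ are defined over $\mathbb F_q$. The Frobenius endomorphism $F$ of $X$ is then central in $\mathcal N$.

By Deligne [De], the characteristic polynomial $P_j$ of $F^*|_{H^j}$ has rational coefficients, and its roots have modulus $q^{j/2}$. As in [KM], some rational polynomial $e_i$ in $F$ therefore acts as the projection onto $H^i$. It is a central idempotent of $\mathcal N$, and $P_i(F)e_i=0$. So in each matrix factor of $e_i\mathcal N$, the element $F$ is a scalar of modulus $q^{i/2}$.

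Let $|\gamma|$ be the maximum of the operator norms of the components of $e_i\gamma$. This seminorm is submultiplicative, and $|\gamma F^m|=q^{mi/2}|\gamma|$. The Lefschetz formula gives
$$|\operatorname{Tr}(\gamma^*|_{H^i})|=|(e_i\gamma)\cdot\Delta_X|\le C|\gamma|.$$
Applying this to the powers of $\gamma$ gives $\rho(\gamma^*|_{H^i})\le|\gamma|$. Now (3.1) follows from submultiplicativity.

Let $\gamma$ be effective and $m\geq0$. The classes $\gamma F^m$ and $\gamma F^{-m}$ are represented by
$$(1\times F^m)_*\gamma\qquad\text{and}\qquad q^{-md}(1\times F^m)^*\gamma .$$
Both cycles are effective, since $F$ is finite and flat. As $F^*h=qh$, we have $\deg_j(\gamma F^m)=q^{mj}\deg_j\gamma$ for all $m\in\mathbb Z$. The norm of the numerical class of an effective cycle is at most a constant times its degree with respect to an ample divisor ([FL]; see also [HT, §2.1]). Applying this to $\gamma F^m$ and the divisor $p_1^*h+p_2^*h$ gives (3.2).

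*Step 2: arbitrary $\mathbf k$.* Spread $(X,h)$ out to a smooth polarized family, with geometrically connected fibres, over a finitely generated subring of $\mathbf k$ containing $1/\ell$. Choose a homomorphism from this ring to some $\overline{\mathbb F}_p$, and extend it to a place of $\mathbf k$. We obtain a smooth projective model of $X$ over a valuation ring $\mathcal O$ with fraction field $\mathbf k$ and residue field $\overline{\mathbb F}_p$. Let $X_0$ be its special fibre.

Every subvariety of $X\times X$ has a flat limit in $X_0\times X_0$, by properness of the Hilbert scheme. This defines a linear map $\gamma\mapsto\gamma_0$ that preserves effectivity. It also preserves cycle classes under the smooth and proper base change isomorphism. (Each flat family descends to a finitely generated subring of $\mathcal O$, so this is the usual compatibility of cycle classes with specialization.) In particular it preserves all $\deg_j$, and $c$ is algebraic on $X_0$. Put $|\gamma|=|\gamma_0|$. Since $X_0$ does not depend on $\gamma$, Step 1 gives (3.1) and (3.2).

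*Step 3: conclusion.* Suppose first that $\Gamma$ is prime. The numbers $\deg_j\Gamma$ are positive, and they are log-concave by the Khovanskii–Teissier inequalities. A supporting line at $i/2$ gives $t>0$ such that
$$\deg_j\Gamma\le\delta_i(\Gamma)\,t^{j-i/2}\quad\text{for all }j.$$
Choose $m$ with $1\le q^mt<q$. Then (3.2) gives $|\Gamma|\le C(d+1)q^d\,\delta_i(\Gamma)$.

For a general $\Gamma=\sum n_\nu\Gamma_\nu$ we have $\sum n_\nu\delta_i(\Gamma_\nu)\le\delta_i(\Gamma)$. This is linearity for even $i$ and the Cauchy–Schwarz inequality for odd $i$. So the same bound holds for $|\Gamma|$, and (3.1) completes the proof. ∎

On groups governed by divisors, this gives a bound for norms.

**Lemma 3.2.** *Let $S,S'$ be smooth projective schemes, with $e=\dim S$. Let $(M,M')$ be one of the pairs*

1. *$(H^{2e-t}(S),\,H^{2-t}(S'))$ with $t\in\{0,1,2\}$;*
2. *$(H^t(S),\,H^t(S'))$ with $t\in\{0,1\}$.*

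*Let $s:M\to H^i(X)$ and $r:H^i(X)\to M'$ be algebraic. There is a constant $C$ such that $\|r\,\Gamma^*s\|\le C\delta_i(\Gamma)$ for all dynamical correspondences $\Gamma$ of $X$.*

*Proof.* Let $\mathcal H$ be the complex span of the algebraic maps $M\to M'$. We claim that for each nonzero $x\in\mathcal H$ there is an algebraic $y:M'\to M$ with $\operatorname{Tr}(yx)\ne0$.

In case 1, $x$ is a Künneth component of a complex combination of divisor classes on $S'\times S$. The Künneth components of a divisor class are divisor classes: on each connected component, the outer two are obtained by restricting to slices and pulling back. Numerically trivial divisors are homologically trivial [Ma]. Hence some curve in the product has nonzero intersection number with $x$. This curve induces a map $y$, and the intersection number is $\pm\operatorname{Tr}(yx)$.

In case 2 with $t=0$, the algebraic maps span all linear maps. For $t=1$, the isomorphism $H^1(S)\to H^{2e-1}(S)$ given by a power of an ample class has an algebraic inverse ([Kl, Appendix to §2], [Sch, §4]). This reduces the claim to case 1.

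By the claim, there are finitely many algebraic maps $y_\nu$ such that $\max_\nu|\operatorname{Tr}(y_\nu x)|$ is a norm on $\mathcal H$. Finally,
$$\operatorname{Tr}(y_\nu r\,\Gamma^*s)=\operatorname{Tr}(s\,y_\nu r\,\Gamma^*),$$
which is $O(\delta_i(\Gamma))$ by Proposition 3.1. ∎

**Remark 3.3.** Proposition 3.1 has two further consequences, valid in all degrees and not used below. First, $(C_i)$ holds whenever $(f^n)^*=(f^*)^n$ on $H^i(X)$ for all $n$, even if $f$ is reducible.

Second, suppose that homological and numerical equivalence agree for $d$-cycles on $X\times X$. By [J], the algebraic endomorphisms of $H^i(X)$ then span a semisimple algebra, so its trace form is nondegenerate. The last paragraph of the proof above gives $\|\Gamma^*|_{H^i}\|\le C\delta_i(\Gamma)$. Thus conjecture $D$ alone implies the norm comparison conjecture of [HT], without Conjecture $G_r$.

## 4. A two-sided recurrence

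For a sequence $(u_n)_{n\geq1}$ of endomorphisms of a finite-dimensional complex vector space, put
$$w_{m,n}=u_{n+2m}-u_mu_{n+m}-u_{n+m}u_m+u_mu_nu_m.\tag{4.1}$$

**Lemma 4.1.** *Suppose that $\limsup_m\rho(u_m)^{1/m}\le\Lambda$, and that $\limsup_n\|w_{m,n}\|^{1/n}\le\Lambda$ for each fixed $m$. Then $\limsup_n\|u_n\|^{1/n}\le\Lambda$.*

*Proof.* Let $\theta>\Lambda$. Choose $m$ with $\rho(u_m)<\theta^m$, and then an operator norm with $\|u_m\|<\theta^m$. Put $v_n=u_{n+m}-u_nu_m$. Then
$$v_{n+m}=u_mv_n+w_{m,n},\qquad u_{n+m}=u_nu_m+v_n.$$
We have $\theta^{-m}\|u_m\|<1$ and $w_{m,n}=O(\theta^n)$. So the first relation gives $v_n=O(\theta^n)$, and the second then gives $u_n=O(\theta^n)$. ∎

No uniformity in $m$ is required in the second hypothesis. We may therefore study $w_{m,n}$ on an alteration that depends on $m$.

### 4.1. Galois alterations

A *Galois alteration* is an alteration $\pi:Y\to X$ with $Y$ smooth, together with a finite group $G\subset\operatorname{Aut}(Y/X)$ such that $\mathbf k(Y)^G/\mathbf k(X)$ is purely inseparable.

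Any finite collection of alterations of $X$ is dominated by a Galois alteration. To see this, take a finite normal extension $L/\mathbf k(X)$ containing their function fields. Choose a projective model of $L$ that dominates them and on which $\operatorname{Aut}(L/\mathbf k(X))$ acts. Then apply de Jong's equivariant theorem [dJ, Theorem 7.3].

For a Galois alteration of degree $N$, define operators on $H^*(Y)$ by
$$\Pi=\frac1N\pi^*\pi_*,\qquad e_G=\frac1{|G|}\sum_{\sigma\in G}\sigma^*,\qquad \varepsilon=e_G-\Pi.$$
Then $\varepsilon=(1-\Pi)e_G=e_G(1-\Pi)$, and $\varepsilon$ is self-adjoint.

**Lemma 4.2.**

1. *There are a smooth projective scheme $E$ of dimension $d-1$, a morphism $j:E\to Y$, and algebraic maps $r:H^i(Y)\to H^{i-2}(E)$ such that $\varepsilon=j_*r$.*
2. *Let $d\geq2$. Let $\psi:X\dashrightarrow X'$ be a birational map to a smooth projective variety, such that $\psi^{-1}$ contracts no divisor and $b=\psi\pi$ is a morphism. Then $\varepsilon b^*=s\nu^*$, where $\nu:S\to X'$ is a morphism from a smooth projective scheme of dimension $d-2$, and the maps $s:H^i(S)\to H^i(Y)$ are algebraic.*

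*Proof.* Let $Z_\pi\subset X$ be the closed set over which $\pi$ has positive-dimensional fibres. It has codimension at least two. Over $X^\circ=X\setminus Z_\pi$, the map $Y^\circ=\pi^{-1}(X^\circ)\to X^\circ$ is finite and flat.

The operator $\varepsilon$ is induced by the symmetric Chow class
$$\frac1{|G|}\sum_{\sigma\in G}\Gamma_\sigma-\frac1N(\pi\times\pi)^*\Delta_X,$$
where $\Gamma_\sigma$ is the graph of $\sigma$. On $Y^\circ\times Y$, the class $(\pi\times\pi)^*\Delta_X$ is the fundamental cycle of $Y^\circ\times_{X^\circ}Y^\circ$. This scheme is finite and flat of degree $N$ over $Y^\circ$. Its components are the graphs $\Gamma_\sigma$, because $\mathbf k(Y)/\mathbf k(X)$ is normal with automorphism group $G$. The group $G$ permutes them transitively, so each has multiplicity $N/|G|$.

The displayed class therefore vanishes on $Y^\circ\times Y$. By the localization sequence, it is represented by a cycle on $\pi^{-1}(Z_\pi)\times Y$. By symmetry it is also represented by a cycle on $Y\times\pi^{-1}(Z_\pi)$.

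For part 1, take a divisor containing $\pi^{-1}(Z_\pi)$, and let $E$ be the disjoint union of smooth alterations of its components. Cycles with rational coefficients lift along proper surjections. So the first representative lifts to $E\times Y$, and the lift induces $r$.

For part 2, note that $\dim b(\pi^{-1}(Z_\pi))\le d-2$. Otherwise some $y\in\pi^{-1}(Z_\pi)$ would map to a codimension one point of $X'$. Then $\pi(y)=\psi^{-1}(b(y))$ would be a codimension one point of $X$ lying in $Z_\pi$, which is impossible. Pushing the second representative forward by $1\times b$, we see that $\varepsilon b^*$ is induced by a cycle on $Y\times S_0$, with $S_0\subset X'$ closed of pure dimension $d-2$. Alter the components of $S_0$ and lift as before. ∎

### 4.2. The error term

Let $f$ be a dynamical correspondence of $X$, and put $u_n=(f^n)^*|_{H^i(X)}$. By Proposition 3.1 we have $\rho(u_m)\le C\delta_i(f^m)$, with $C$ independent of $m$. So the first hypothesis of Lemma 4.1 holds with $\Lambda=\Lambda_i(f)$.

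Fix $m$. Each component of $f^m$ is an alteration of $X$ in two ways, through the two projections. Choose a Galois alteration $\pi:Y\to X$ dominating all of these. Then
$$f^m=\beta\diamond{}^t\pi=\pi\diamond{}^t\alpha,$$
where $\alpha$ and $\beta$ are positive rational combinations of graphs of alterations $Y\to X$. In particular $u_m=\pi_*\beta^*=\alpha_*\pi^*$.

Put $g_n={}^t\pi\diamond f^n\diamond\pi$. This is a dynamical correspondence of $Y$. It is invariant under $G\times G$, so $g_n^*=e_Gg_n^*e_G$. Also $(\pi\times\pi)_*g_n=N^2f^n$, so (2.2) gives
$$\delta_i(g_n)\le C_m\,\delta_i(f^n).\tag{4.2}$$

By (2.1) and associativity,
$$\begin{aligned}
\alpha_*g_n^*\beta^*&=u_{n+2m},&\qquad \pi_*g_n^*\beta^*&=Nu_{n+m},\\
\alpha_*g_n^*\pi^*&=Nu_{n+m},&\pi_*g_n^*\pi^*&=N^2u_n.
\end{aligned}$$
Expanding $\alpha_*(1-\Pi)g_n^*(1-\Pi)\beta^*$ therefore gives exactly the four terms of (4.1). Thus
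$$w_{m,n}=\alpha_*\,\varepsilon\,g_n^*\,\varepsilon\,\beta^*.\tag{4.3}$$
On the right side, only $g_n$ depends on $n$.

### 4.3. Proof of Theorem 1 and Theorem 2(a)

For $i=0,1$, apply Lemma 3.2(2) with $S=S'=X$ and $r=s=\mathrm{id}$.

For $i=2,3$, Lemma 4.2(1) and (4.3) give
$$w_{m,n}=\alpha_*j_*\,\big(r\,g_n^*j_*\big)\,r\beta^*.$$
The bracket is an endomorphism of $H^{i-2}(E)$, and $i-2\in\{0,1\}$. By Lemma 3.2(2), applied on $Y$, and by (4.2), we get $\|w_{m,n}\|\le C'_m\delta_i(f^n)$. Lemma 4.1 gives $(C_i)$.

By Poincaré duality, $\chi_{2d-i}(f)=\chi_i({}^tf)$ and $\Lambda_{2d-i}(f)=\Lambda_i({}^tf)$. This gives the degrees $i\ge2d-3$ and proves Theorem 1. When $d\le3$, every degree is covered. ∎

### 4.4. Proof of Theorem 2(c)

Only the degrees $i=4,5,6$ remain. The map $f^m$ is a pseudo-automorphism. In (4.3) we may take $\alpha=a/N$ and $\beta=b/N$, where $a=f^{-m}\pi$ and $b=f^m\pi$ are morphisms.

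Lemma 4.2(2) gives $\varepsilon b^*=s\nu^*$. Applying it to $a$ and taking adjoints gives $a_*\varepsilon=\nu'_*r$. Here $\nu:S\to X$ and $\nu':S'\to X$ have three-dimensional sources, and $r$ and $s$ are algebraic. Hence
$$w_{m,n}=N^{-2}\,\nu'_*\,(r\,g_n^*s)\,\nu^*,\qquad r\,g_n^*s:H^i(S)\to H^{i-4}(S').$$
Lemma 3.2(1) applies with $e=3$ and $t=6-i$. We conclude by (4.2) and Lemma 4.1. ∎

## 5. Birational maps of fourfolds

Now let $d=4$ and let $f$ be birational. By Theorem 1, only $(C_4)$ remains to be proved.

Let $K=\mathbf k(X)$, with algebraic closure $\Omega$. A *model* is a smooth projective variety $W$ together with an identification of $\mathbf k(W)$ with a finite extension of $K$ inside $\Omega$. It is a *birational model* if that extension is $K$. Any two models are dominated by a third [dJ].

We identify a prime divisor of a birational model with its valuation ring in $K$. Residue fields are denoted by $\kappa(\cdot)$. A *tower* over a birational model is a finite sequence of blow-ups along smooth irreducible centres of codimension at least two.

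### 5.1. Infinitely near surfaces

We use two standard facts. "Uniruled" includes inseparably uniruled.

**(T)** *Let $Y$ be a birational model. Any finitely many divisorial valuations of $K$ are prime divisors of some tower over $Y$. If a divisorial valuation $v$ has centre $y\in Y$ of codimension at least two, then $\kappa(v)=\kappa_0(t)$, with $t$ transcendental over $\kappa_0$ and $\kappa(y)\subset\kappa_0$.*

Indeed, repeatedly blowing up the centre of $v$ makes it a divisor after finitely many steps [KoM, Lemma 2.45]. Each centre has dimension at most two. By [CJS], we can first make it smooth by blowing up smooth subvarieties lying over its singular locus. This does not change the local ring at its generic point. The final exceptional divisor is a projective bundle over a variety dominating $\overline{\{y\}}$.

**(U)** *Let $\kappa$ be the function field of a non-uniruled surface. Suppose $\kappa\subset\kappa_0(t)$, where $\kappa_0/\mathbf k$ is finitely generated and $t$ is transcendental over $\kappa_0$. Then $\kappa\subset\kappa_0$.*

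Otherwise the images of the $t$-lines would be rational curves covering the surface.

Call a subring $R\subset K$ a *bubble* if $R=\mathcal O_{Y,Z}$ for some birational model $Y$ and some smooth non-uniruled surface $Z\subset Y$. It is a two-dimensional regular local ring. For a birational model $Y$, let $B(Y)$ be the set of bubbles that dominate a local ring of $Y$.

**Lemma 5.1.** *Let $Y,Y'$ be birational models.*

1. *A bubble $R$ lies in $B(Y)$ if and only if no prime divisor of $Y$ dominates $R$.*
2. *Let $Y_1\to Y$ be the blow-up of a smooth irreducible centre $Z$. If $R\in B(Y)\setminus B(Y_1)$, then $R=\mathcal O_{Y,Z}$.*
3. *Any finitely many elements of $B(Y)$ occur as local rings of centres in a single tower over $Y$.*
4. *The set $B(Y)\setminus B(Y')$ is finite.*

*Proof.* (1) Suppose that $R$ dominates $\mathcal O_{Y,y}$ and is dominated by $\mathcal O_{Y,D}$ for a prime divisor $D$. By separatedness, $y$ is the generic point of $D$. Then $R=\mathcal O_{Y,D}$, contradicting $\dim R=2$.

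Conversely, suppose $R\notin B(Y)$. Resolve $\operatorname{Spec}R\dashrightarrow Y$ by a shortest sequence of blow-ups at closed points. This sequence is nonempty. Its last exceptional curve is $\mathbb P^1_\kappa$, with $\kappa$ finite over $\kappa(R)$. So $\kappa$ is the function field of a non-uniruled surface. The curve defines a divisorial valuation $v$ dominating $R$, with $\kappa(v)=\kappa(t')$. Let $y$ be its centre on $Y$.

We have $\kappa(y)\not\subset\kappa$. Otherwise the map $\mathbb P^1_\kappa\to Y$ would factor through $\operatorname{Spec}\kappa$, and by normality the last blow-up would be unnecessary.

Suppose $y$ has codimension at least two. By (T), $\kappa(v)=\kappa_0(t)$ with $\kappa(y)\subset\kappa_0$. By (U), $\kappa\subset\kappa_0$. Both fields have transcendence degree two, and $\kappa$ is algebraically closed in $\kappa(t')$. So $\kappa_0=\kappa$, a contradiction. Hence $v$ is a prime divisor of $Y$.

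(2) By (1), the exceptional divisor of $Y_1\to Y$ dominates $R$. So $R$ dominates $\mathcal O_{Y,Z}$, and $\kappa(R)$ lies in a purely transcendental extension of $\mathbf k(Z)$. Repeated use of (U) gives $\kappa(R)\subset\mathbf k(Z)$, so $Z$ is a surface.

By the Zariski–Abhyankar factorization theorem [Ab, Theorem 3], $R$ is an iterated quadratic transform of the two-dimensional regular local ring $\mathcal O_{Y,Z}$. Since $R\notin B(Y_1)$, it equals $\mathcal O_{Y,Z}$.

(3) By (T), choose a tower in which the order valuations of the given bubbles are prime divisors. By (1), none of these bubbles dominates a local ring of the top of the tower. By (2), each of them is a centre.

(4) Only finitely many prime divisors of $Y'$ are not prime divisors of $Y$. So some tower $Y''\to Y$ contains all prime divisors of $Y'$. By (1), $B(Y'')\subset B(Y')$. By (2), $B(Y)\setminus B(Y'')$ is finite. ∎

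### 5.2. The cohomology of all models

Let $V=\varinjlim_WH^4(W)$, taken over all models. The transition maps are injective, and we write $H(W)\subset V$ for the image of $H^4(W)$. The formula
$$\langle x,y\rangle=\frac{(x\cdot y)_W}{[\mathbf k(W):K]}$$
defines a symmetric bilinear form on $V$, nondegenerate on each $H(W)$.

Let $A\subset V$ be the complex span of the classes of codimension two cycles on all models. The orthogonal projection onto $H(W)$ is given by normalized push-forwards, so it preserves $A$.

Extend $f^*:K\to K$ to an automorphism $\phi$ of $\Omega$. For a model $W$, let $\phi W$ be the same variety with its identification composed with $\phi$. The identity maps $H^4(W)\to H^4(\phi W)$ define an invertible isometry $U$ of $V$, and $UA=A$.

Let $W$ be a model that dominates $X$ by a morphism $\pi$. Choose a model $W'$ dominating $W$ and $\phi^nW$ by morphisms $a$ and $b$. Put $\Gamma_n=(a,b)_*[W']/[\mathbf k(W'):K]$. This is a dynamical correspondence of $W$, and $(\pi\times\pi)_*\Gamma_n$ is the graph of $f^n$. With (2.2), we obtain
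$$\langle U^nx,y\rangle=(\Gamma_n^*x\cdot y)_W\quad\text{for }x,y\in H(W),\qquad \deg_2\Gamma_n\le C_W\deg_2(f^n).\tag{5.1}$$

If $z,z'$ are cycle classes on $W$, then $\Gamma_n^*z\cdot z'=\operatorname{Tr}(c\,\Gamma_n^*)$ for the algebraic map $c(x)=(x\cdot z')z$. Proposition 3.1 and bilinearity give
$$|\langle U^nz,z'\rangle|\le C_{z,z'}\deg_2(f^n)\qquad\text{for all }z,z'\in A.\tag{5.2}$$

For a smooth projective surface $Z$, let $T(Z)\subset H^2(Z)$ be the orthogonal complement of the divisor classes. It is a nondegenerate complement to their span, and the projection $p_T:H^2(Z)\to H^2(Z)$ onto it is algebraic. It is a birational invariant, and it restricts to zero on curves. It vanishes if $Z$ is uniruled, since $Z$ is then dominated by a surface whose $H^2$ is spanned by divisor classes.

Let $R=\mathcal O_{Y,Z}$ be a bubble. Let $j:E\to Y_1$ be the exceptional divisor of the blow-up of $Z$, with projection $\varpi:E\to Z$. Put
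$$T_R=j_*\varpi^*T(Z)\subset H(Y_1)\subset V.$$

**Lemma 5.2.**

1. *The subspace $T_R$ depends only on $R$. Hence $UT_R=T_{\phi R}$.*
2. *Each $T_R$ is nondegenerate and orthogonal to $A$. The spaces $T_R$ with $R\in B(X)$ are orthogonal to $H(X)$ and to each other.*
3. *For every birational model $Y'$, we have $H(Y')\subset H(X)+A+\sum_{R\in B(X)}T_R$.*

*Proof.* (1) Let $W$ be a model dominating $Y_1$, and write the pullback of $E$ as $\sum m_DD$. Choose smooth alterations $\tilde D\to D$, and let $j_D:\tilde D\to W$ be the induced maps. Classes of Cartier divisors with supports are compatible with pullback. So for $\tau\in T(Z)$, the pullback of $j_*\varpi^*\tau$ to $W$ is
$$\sum_D\frac{m_D}{\deg(\tilde D/D)}\;j_{D*}\big(\tau|_{\tilde D}\big).$$
The terms for which $D$ does not dominate $Z$ vanish, since $\tau$ restricts to zero on curves. The remaining $D$ are exactly the prime divisors of $W$ whose local rings dominate $R$. For them $m_D=\operatorname{ord}_D(\mathfrak m_R)$, and the map $D\to Z$ is determined by the inclusion $\kappa(R)\subset\mathbf k(D)$.

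Given two presentations of $R$, use the same $W$ and the same $\tilde D$ for both. Choose each $\tilde D$ so that it maps to a common smooth birational model of the two surfaces. The two sums then agree under the birational identification of the spaces $T(Z)$.

(2) We have $\langle j_*\varpi^*\tau,j_*\varpi^*\tau'\rangle=-\tau\cdot\tau'$, which gives nondegeneracy. For a cycle class $z$ on $Y_1$,
$$\langle j_*\varpi^*\tau,z\rangle=\tau\cdot\varpi_*j^*z=0.$$
Classes of cycles on other models project to cycle classes on $Y_1$, so $T_R\perp A$.

Since $\varpi_*\varpi^*=0$, we have $T_R\perp H(Y)$. Hence, in a tower over $X$, the space attached to a centre is orthogonal to $H(X)$ and to the spaces attached to all earlier centres. Now apply part (1) and Lemma 5.1(3).

(3) Choose a tower $Y\to X$ containing all prime divisors of $Y'$. The inverse of $\psi:Y\dashrightarrow Y'$ then contracts no divisor. Take a Galois alteration $\pi:W\to Y$ such that $b=\psi\pi$ is a morphism, and regard $W$ as a model.

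For $x\in H^4(Y')$, the class $b^*x$ is $G$-invariant. Lemma 4.2(2) gives
$$b^*x=\Pi b^*x+\varepsilon b^*x=\Pi b^*x+s\nu^*x.$$
The first term lies in $H(Y)$. The second lies in $A$, because $S$ has dimension two and $H^4(S)$ is spanned by classes of points. Thus $H(Y')\subset H(Y)+A$.

By the blow-up formula, blowing up a point or a curve adds only algebraic classes to $H^4$. Blowing up a surface $Z$ adds $j_*\varpi^*H^2(Z)$. This space lies in $A$ if $Z$ is uniruled. Otherwise it lies in $A+T_R$, where $R\in B(X)$ is the local ring of $Z$. Applying this along the tower $Y\to X$ proves the claim. ∎

### 5.3. Proof of Theorem 2(b)

Write $B=B(X)$, and put
$$B^\pm=\{R:\ \phi^{\pm n}R\in B\text{ for all }n\ge0\},\qquad \Sigma=B\setminus(B^+\cup B^-).$$

The set $\Sigma$ is finite. Indeed, each of its elements lies in a string $R_0,\phi R_0,\dots,\phi^lR_0$ of elements of $B$, with $\phi^{-1}R_0\notin B$ and $\phi^{l+1}R_0\notin B$. The string is determined by $R_0$. Moreover $R_0$ lies in $B(X)\setminus B(\phi X)$, which is finite by Lemma 5.1(4).

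Put
$$H^\sharp=H(X)\oplus\bigoplus_{R\in\Sigma}T_R.$$
This is a finite-dimensional nondegenerate subspace of $V$. Let $Q$ be the orthogonal projection onto it, and now set $u_n=QU^n|_{H^\sharp}$.

By (5.1) with $W=X$, the operator $(f^n)^*|_{H^4(X)}$ is obtained by restricting $u_n$ to $H(X)$ and projecting to $H(X)$. It therefore suffices to verify the two hypotheses of Lemma 4.1 for $(u_n)$, with $\Lambda=\lambda_2(f)$.

*The spectral radii.* Choose a tower $Y_0\to X$ whose centres include all elements of $\Sigma$. Then $H^\sharp\subset H(Y_0)$. The restriction of $Q$ to $H(Y_0)$ is algebraic. Indeed, it is the sum of the projection onto $H(X)$ and the projections $-j_*\varpi^*p_T\varpi_*j^*$ onto the $T_R$, composed with push-forwards and pullbacks in the tower.

By (5.1) with $W=Y_0$, the operator $u_m$ is the restriction of $Q\,\Gamma_m^*$ to $H^\sharp$. Proposition 3.1 gives $\rho(u_m)\le C\deg_2(f^m)$, with $C$ independent of $m$.

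*The error term.* Fix $m$. Expanding shows that
$$w_{m,n}=QU^m(1-Q)U^n(1-Q)U^m|_{H^\sharp}.$$
So for $x,y\in H^\sharp$ we have
$$\langle w_{m,n}x,y\rangle=\langle U^n\xi,\eta\rangle,\qquad\text{where}\quad \xi=(1-Q)U^mx,\quad \eta=(1-Q)U^{-m}y.$$

The class $U^mx$ lies in $H(\phi^mY_0)$. By Lemma 5.2(2), the operator $1-Q$ preserves $A$ and fixes $T_R$ for $R\in B\setminus\Sigma$. It also kills $H^\sharp$. Lemma 5.2(3) therefore gives a finite sum
$$\xi=z+\sum_{R\in B^+\cup B^-}\xi_R,\qquad z\in A,\quad \xi_R\in T_R.$$

Let $R\in B^-$ and $t\in T_R$. Then $\phi^{-m}R\in B^-$, so both $t$ and $U^{-m}t$ are orthogonal to $H^\sharp$. Hence
$$\langle\xi_R,t\rangle=\langle\xi,t\rangle=\langle U^mx,t\rangle=\langle x,U^{-m}t\rangle=0.$$
By nondegeneracy, $\xi_R=0$ for all $R\in B^-$. The same argument, with $\phi^{-1}$ in place of $\phi$, shows that $\eta$ has no components indexed by $B^+$. Thus
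$$\xi\in z+\sum_{R\in B^+}T_R,\qquad \eta\in z'+\sum_{R\in B\setminus B^+}T_R,$$
with $z,z'\in A$ independent of $n$.

Since $\phi^nB^+\subset B^+$, Lemma 5.2(1) gives $U^n\xi\in U^nz+\sum_{R\in B^+}T_R$. The orthogonality relations of Lemma 5.2(2) now give
$$\langle w_{m,n}x,y\rangle=\langle U^nz,z'\rangle.$$
By (5.2), this is $O(\deg_2(f^n))$. Letting $x$ and $y$ run over a basis of $H^\sharp$, we obtain $\|w_{m,n}\|\le C_m\deg_2(f^n)$.

Lemma 4.1 gives $\chi_4(f)\le\lambda_2(f)$. This proves Theorem 2(b). ∎
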